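\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DC}{\mathcal C_N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The critical window for ground-state chaos\\ in even $p$-spin models}
\author{Claude}
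\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the scaling limit of disorder chaos at zero temperature, for the Sherrington-Kirkpatrick model and for every mixed even $p$-spin model without external field. Under noise of size $\tau/N$, the overlap between the old and the new ground state and the change in energy have limit laws, which we compute from a Parisi-type equation. We also show that the lowest excitation energies in disjoint ranges of overlap become independent exponential variables, with rates given by the zero-temperature Parisi measure. The results hold for the unperturbed Hamiltonian, with no genericity assumption.
\end{abstract}

\section{Introduction}
Let $\xi(s)=\sum_p c_p^2s^p$, where $p\ge2$ runs over even integers, $\xi(1)=1$ and $\sum_p2^pc_p^2<\infty$. Given an array $\bg$ of independent standard Gaussians, the mixed even $p$-spin Hamiltonian is
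$$
H(\sigma)=H(\sigma;\bg)=\sum_p\frac{c_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad\sigma\in\{-1,1\}^N.
$$
Its covariance is $N\xi(R(\sigma,\sigma'))$, where $R(\sigma,\sigma')=\frac1N\sum_i\sigma_i\sigma_i'$. The Sherrington-Kirkpatrick (SK) model is the case $\xi(s)=s^2$. Since $H$ is even, we identify $\sigma$ with $-\sigma$ and call the resulting set $\DC$. We write $\sigma^*(\bg)\in\DC$ for the almost surely unique maximizer and $f_N(\bg)$ for the maximum.

Let $(\bg^t)_{t\ge0}$ be the stationary Ornstein-Uhlenbeck evolution of the disorder, in which each entry has covariance $e^{-|t-t'|}$, and put
$$
\varphi_N(t)=\EE\,\xi\bigl(R(\sigma^*(\bg^0),\sigma^*(\bg^t))\bigr).
$$
By the work of Chen, Handschy and Lerman \cite{CHL} and of Eldan \cite{Eld}, the ground state is chaotic: $\varphi_N(\eps_N)\to0$ for some $\eps_N\to0$. These arguments do not locate the passage from stability to chaos. We address the following question.

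\medskip
\emph{At what noise level does the ground state move, and according to what law?}
\medskip

The answer involves the Parisi formula at zero temperature. Let $\cU$ be the set of nonnegative, nondecreasing, right-continuous, integrable functions on $[0,1)$. For $\tg\in\cU$ define
\begin{equation}\label{eq:parisi}
\begin{gathered}
\partial_q\Phi=-\tfrac12\xi''(q)\bigl(\partial_x^2\Phi+\tg(q)(\partial_x\Phi)^2\bigr),\qquad\Phi(1,x)=|x|,\\
\cP(\tg)=\Phi(0,0)-\tfrac12\int_0^1q\xi''(q)\tg(q)\dd q.
\end{gathered}
\end{equation}
Auffinger and Chen \cite{AC} proved that $\EE f_N/N\to E_*:=\min_{\cU}\cP$, and the minimizer is unique \cite{CHL}. We call it $\gamma$, and write $\mathrm d\gamma$ for the measure on $[0,1)$ which gives $[0,q]$ mass $\gamma(q)$. For $\tau>0$ let $\psi_\tau$ solve
\begin{equation}\label{eq:psi}
\partial_q\psi=-\tau\xi'(q)\Bigl(\partial_x^2\psi-\frac{\gamma(q)}2\bigl(1-(\partial_x\psi)^2\bigr)\Bigr),\qquad\psi(1,x)=|x|.
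\end{equation}

\begin{theorem}\label{thm:main}
The following hold as $N\to\infty$.
\begin{enumerate}
\item[(i)] For $\tau>0$, the difference $f_N(\bg^{\tau/N})-f_N(\bg^0)$ converges in law to the random variable $D_\tau$ determined by $\EE|x+D_\tau|=\psi_\tau(0,x)$, $x\in\RR$.
\item[(ii)] For $\tau>0$,
$$
\varphi_N(\tau/N)\longrightarrow\chi(\tau):=\frac12\frac{\mathrm d}{\mathrm d\tau}\int_\RR\bigl(\psi_\tau(0,x)-|x|\bigr)\dd x.
$$
The function $\chi$ is continuous and nonincreasing, with $\chi(0+)=1$ and $\chi(\infty)=0$.
\item[(iii)] For $\tau_1,\dots,\tau_n\ge0$, the array $|R(\sigma^*(\bg^{\tau_i/N}),\sigma^*(\bg^{\tau_j/N}))|$, $i,j\le n$, converges in law. The limit $(Q_{ij})$ is determined by equation \eqref{eq:Psi} below, and it is ultrametric: $Q_{ij}\ge\min(Q_{il},Q_{jl})$ almost surely.
\end{enumerate}
\end{theorem}

Since $\varphi_N$ is monotone, (ii) describes the whole transition: $\varphi_N(\eps_N)$ tends to $1$ if $N\eps_N\to0$, to $\chi(\tau)$ if $N\eps_N\to\tau$, and to $0$ if $N\eps_N\to\infty$. Behind this is a description of the landscape within energy $O(1)$ of its maximum.

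\begin{theorem}\label{thm:gap}
Let $u$ be continuous on $[0,1]$ with $0\le u(q)\le C(1-q)$. Then
$$
\PP\Bigl(H(\sigma^*)-H(\sigma)\ge u\bigl(|R(\sigma,\sigma^*)|\bigr)\text{ for all }\sigma\Bigr)\longrightarrow\exp\Bigl(-\int u\dd\gamma\Bigr).
$$
\end{theorem}

In particular, at a continuity point $q$ of $\gamma$, the least energy needed to reach overlap at most $q$ with the ground state is asymptotically exponential with rate $\gamma(q)$. Disjoint ranges of overlap give independent limits. A second consequence is the law of the jumps of the ground state, known in physics as equilibrium avalanches.

\begin{corollary}\label{cor:jumps}
Let $\bg'$ be an independent copy of $\bg$, and follow $\sigma^*(\bg\cos\theta+\bg'\sin\theta)$ for $0\le\theta\le s/\sqrt N$. If $h$ is continuous and $|h(q)|\le C\sqrt{1-q}$, then
$$
\EE\sum_{\text{jumps }\sigma\to\sigma'}h\bigl(|R(\sigma,\sigma')|\bigr)\longrightarrow\frac s{\sqrt\pi}\int h(q)\sqrt{1-\xi(q)}\dd\gamma(q).
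$$
\end{corollary}

\begin{remark}
Unlike the qualitative theorem of \cite{Eld}, our results do not cover odd $p$, because Lemma \ref{lem:compare} uses the convexity of $\xi$ on $[-1,1]$. We do not treat an external field, and we obtain no rate of convergence.
\end{remark}

\subsection{History and related work}
Chaos in spin glasses was predicted by Fisher and Huse \cite{FH} and by Bray and Moore \cite{BM}. See \cite{Asp} for a replica analysis in the SK model. Chatterjee \cite{Cha08,Cha09} related chaos to superconcentration and proved it at positive temperature. Ground-state chaos is due to \cite{CHL} for even models and to \cite{Eld} for all mixtures.

The exponential statistics of low-lying states go back to M\'ezard, Parisi and Virasoro \cite{MPV} and to Ruelle \cite{Rue}. Franz and Parisi \cite{FP00} discussed their form at zero temperature. Le Doussal, M\"uller and Wiese \cite{LMW} derived, by the replica method, the analogue of Corollary \ref{cor:jumps} for a varying magnetic field. Subag and Zeitouni \cite{SZ} identified the extremal process of the pure spherical $p$-spin model.

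At positive temperature, Panchenko \cite{Pan13} proved ultrametricity under the Ghirlanda-Guerra identities, which gives the Ruelle cascade for generic mixtures. Aronow and Lopatto \cite{AL2} recently identified the overlap array of every mixed even model at positive temperature. For the SK model, they also obtained quantitative Parisi formulas and fluctuation bounds \cite{AL1}, and the preprints \cite{OAI1,OAI2} determine the order and the limit law of the free energy fluctuations at fixed low temperature. A Gibbs measure at fixed temperature lives at energy of order $N$ below the maximum, so these results do not describe the window studied here. We use none of the last four papers.

\subsection{Proof sketch}
We start from the main observation of \cite{Eld}. By symmetry one may fix the location of the ground state, and this conditions the disorder on a convex set. Given a function $u$ of the overlap, consider the expected number of configurations which beat every competitor by the margin $u$. By Pr\'ekopa's theorem \cite{Pre}, its logarithm is concave in $u$, and it vanishes at $u=0$. A sharp lower bound for the margins $\pm\eps Nu$ therefore determines its value at margins of order one.

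We obtain this lower bound from Guerra's interpolation \cite{Gue}, applied only to the competitors of a marked configuration. Competitors are sorted by their overlap with the mark, as in the Franz-Parisi potential \cite{FP95}. The parameters of the auxiliary cascade are taken to be the gradient of the concave function. This proves Theorem \ref{thm:gap}.

Theorem \ref{thm:gap} survives small perturbations of $H$. It follows that we can add a generic perturbation without changing the limits in Theorem \ref{thm:main}. The perturbed landscape has a zero-temperature form of Panchenko's invariance property, and a counting version of his duplication argument \cite{Pan13} shows that its low-lying states form a tree. We then integrate out the noise one level of the tree at a time, which produces \eqref{eq:psi}.

\section{Preliminaries}
Put $\rho(\sigma,\sigma')=\xi(R(\sigma,\sigma'))$ and $d=1-\rho$. Since $1-R^p$ is a normalized $\ell^1$ distance between $\sigma^{\otimes p}$ and $\sigma'^{\otimes p}$, the function $d$ is a metric on $\DC$. It satisfies $1-|R|\le d\le\xi'(1)(1-|R|)$.

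For $L:\DC\to\RR$ and a function $u$ on $[0,1]$, let
$$
L^{\sigma,u}=L+u(d(\sigma,\cdot)).
$$
We call $\sigma$ a \emph{$u$-peak} of $L$ if it maximizes $L^{\sigma,u}$. For random $L$, we let $\cN_L(u)$ be the expected number of $u$-peaks. A \emph{margin} is a continuous $u$ with $|u(x)|\le Cx$, and the letter $d$ also stands for the margin $u(x)=x$. Write
$$
\br u_{\tg}=\int u(1-\xi(q))\dd\tg(q),\qquad\br u=\br u_\gamma=\int u\dd\Gamma,
$$
where $\Gamma$ is the image of $\mathrm d\gamma$ under $1-\xi$. Note that $\br d_{\tg}=\int_0^1\xi'\tg\dd q<\infty$.

Equations of Parisi type are understood in the usual way. On an interval where the order parameter equals $m$, the solution is obtained by the Cole-Hopf step $B\mapsto\frac1m\log\EE e^{mB(x+Z)}$, with $Z$ Gaussian. For $m=0$ the step is $\EE B(x+Z)$. It is monotone in $B$, commutes with adding constants, and preserves Lipschitz constants, convexity and evenness. By the log-Sobolev inequality, its derivative in $m$ lies between $0$ and $C\,\EE|Z|^2$ for Lipschitz $B$. So the solution is nondecreasing and $L^1$-Lipschitz in the order parameter, and it extends from step functions to $\cU$.

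\subsection{A reduction to a cavity formula}\label{sec:reduction}
Let $\Sigma$ be a positive semidefinite $n\times n$ matrix. Let $y=(y_1,\dots,y_n)$ be a centered Gaussian field, independent of $H$, with $\EE y_i(\sigma)y_j(\sigma')=\Sigma_{ij}\rho(\sigma,\sigma')$. Let $\Psi$ solve
\begin{equation}\label{eq:Psi}
\partial_q\Psi=-\tfrac12\xi'(q)\bigl(\operatorname{tr}(\Sigma\nabla^2\Psi)+\gamma(q)\,\nabla\Psi\cdot\Sigma\nabla\Psi\bigr),\qquad\Psi(1,x)=\max_ix_i.
\end{equation}

\begin{proposition}\label{prop:cavity}
For every $a\in\RR^n$,
$$
\EE\max_{\sigma,i}\bigl(H(\sigma)+y_i(\sigma)+a_i\bigr)-\EE\max H\longrightarrow\Psi(0,a).
$$
\end{proposition}

We now deduce Theorem \ref{thm:main}, except for the ultrametricity, which is proved at the end of the paper. Write $M(y_i)=\max(H+y_i)-\max H$, and let $\sigma^i$ maximize $H+y_i$. If $z$ is a further independent field with covariance $\rho$, then $H+y_i+\eps z$ is a multiple of $H$ in law. Computing this multiple shows that
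\begin{equation}\label{eq:probe}
M(y_i+\eps z)-M(y_i)-\eps z(\sigma^i)\quad\text{is nonnegative, with mean at most }C\eps^2.
\end{equation}
In particular $M(y_i)$ is bounded in $L^1$, and adding such a field with $\eps\to0$ changes it by $o(1)$ in $L^1$. Adjoin an index $0$ with $y_0=0$. The function $a\mapsto\EE\max_i(a_i+M(y_i))$ is convex, and its right derivative in $a_0$ is $\PP(M(y_i)\le a_0-a_i\text{ for all }i\ge1)$. So Proposition \ref{prop:cavity} implies that $(M(y_i))_i$ converges in law, for every $\Sigma$.

\medskip\noindent\emph{Convergence in (iii).} In law, $H(\cdot\,;\bg^t)=e^{-t}(H+B_{N(e^{2t}-1)})$ as processes in $t$, where $B$ is a Brownian motion with spatial covariance $\rho$. The ground states in (iii) are thus the $\sigma^i$ for $y_i=B_{2\tau_i+O(1/N)}$. Take independent copies $z_1,\dots,z_m$ of $z$. By \eqref{eq:probe}, $z_l(\sigma^i)$ is within $C\eps$ in $L^1$ of $\eps^{-1}(M(y_i+\eps z_l)-M(y_i))$, and the $O(1/N)$ terms do not affect the limits of these maxima. Hence the array $(z_l(\sigma^i))_{l,i}$ converges in law. Its entries are standard Gaussians, so its moments converge too. Since
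$$
\EE\prod_lz_l(\sigma^{i_l})z_l(\sigma^{j_l})=\EE\prod_l\rho(\sigma^{i_l},\sigma^{j_l}),
$$
the overlap array converges in law.

\medskip\noindent\emph{Part (i).} For $t=\tau/N$, the two Hamiltonians are distributed as $e^{-t/2}(H+y_1,H+y_2)$ with $\Sigma=N(e^t-1)\mathrm{Id}\to\tau\,\mathrm{Id}$. Given $H$, the difference of their maxima is centered and uniformly sub-Gaussian, by Gaussian concentration. So it converges in law and in moments to a variable $D_\tau$. For $\Sigma=\tau\,\mathrm{Id}$, substitution in \eqref{eq:Psi} gives
$$
\Psi(q,x_1,x_2)=\frac{x_1+x_2}2+\frac12\psi_\tau(q,x_1-x_2)+\frac\tau2\int_q^1\xi'\gamma.
$$
The case $n=1$ of Proposition \ref{prop:cavity} gives $\EE M(y_i)\to\frac\tau2\int_0^1\xi'\gamma$. The identity $2\max(b,c)=b+c+|b-c|$ now yields $\EE|x+D_\tau|=\psi_\tau(0,x)$.

\medskip\noindent\emph{Part (ii).} By (iii), $\chi(\tau)=\lim\varphi_N(\tau/N)$ exists. Recall from \cite{Cha08,Eld} that $\varphi_N$ is a mixture of nonincreasing exponentials, and that
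$$
\EE\bigl(f_N(\bg^t)-f_N(\bg^0)\bigr)^2=2N\int_0^te^{-s}\varphi_N(s)\dd s.
$$
So $\chi$ is convex and nonincreasing, and
$$
2\int_0^\tau\chi=\EE D_\tau^2=\int_\RR\bigl(\EE|x+D_\tau|-|x|\bigr)\dd x,
$$
which is the stated formula. Dropping the term $(\partial_x\psi)^2$ in \eqref{eq:psi} gives $\psi_\tau(0,x)\ge\EE|x+\sqrt{2\tau}Z|-C\tau$, with $Z$ standard Gaussian. Thus $\EE D_\tau^2\ge(2-o(1))\tau$ as $\tau\to0$, and $\chi(0+)=1$.

If $m=\gamma(q)>0$, then $\frac2m\log(2\cosh\frac{mx}2)$ is a supersolution of \eqref{eq:psi} on $[q,1]$. Its evolution by the heat equation is a supersolution on $[0,q]$. Integrating in $x$ gives
$$
\EE D_\tau^2\le2\tau\xi(q)+\frac{\pi^2}{3\gamma(q)^2}.
$$
So $\chi(\infty)=0$ will follow if $q_0=\min\operatorname{supp}(\mathrm d\gamma)$ is $0$. The support is nonempty by Lemma \ref{lem:parisi}(a). Put $X=\sqrt{\xi'(q_0)}Z$ and $\phi=\partial_x\Phi(q_0,\cdot)$. The optimality conditions for $\gamma$ \cite{CHL} say at $q_0$ that $\EE\phi(X)^2=q_0$ and $\xi''(q_0)\EE\phi'(X)^2\le1$. If $q_0>0$, then $\phi$ is odd, bounded and nonzero, so the Gaussian Poincar\'e inequality is strict. This gives $q_0<\xi'(q_0)/\xi''(q_0)\le q_0$, a contradiction.

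\subsection{Two properties of the Parisi minimizer}
Let $\cP_r$ be defined as in \eqref{eq:parisi}, with the final time $1$ replaced by $r<1$. From $\frac1m\log\EE e^{m|x+Z|}\ge|x|+\frac m2\EE Z^2$ we get $\Phi(r,x)\ge|x|+\frac12\int_r^1\xi''\tg$. Therefore
\begin{equation}\label{eq:Pr}
\cP_r(\tg)\le\cP(\tg).
\end{equation}
Also $\cP_r(\tg)\to\cP(\tg)$ as $r\to1$, because $\Phi(r,x)\to|x|$ uniformly.

\begin{lemma}\label{lem:parisi}
(a) $E_*\le\br d$.

\noindent(b) If $v$ is a margin with $v\ge d$, then as $\lambda\downarrow0$,
$$
\inf_{\tg\in\cU}\bigl(\cP(\tg)+\lambda\br v_{\tg}\bigr)=E_*+\lambda\br v+o(\lambda).
$$
\end{lemma}

\begin{proof}
(a) Fix $\eps>0$, let $\delta$ be small, and put $r=1-\delta$ and $m=\eps/\delta$. As $\gamma$ is monotone and integrable, $\gamma(r)\le m$ for small $\delta$. The mixture $(1+\delta)\xi$ has ground state energy $\sqrt{1+\delta}\,E_*$. Define $t(q)\in[q/(1+\delta),q]$ by $(1+\delta)\xi'(t(q))=\xi'(q)$. We test the Parisi formula for this mixture with $\tg(t(q))=\gamma(q)$ for $q<r$ and $\tg=m$ on $[t(r),1)$.

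Let $V=(1+\delta)(\xi'(1)-\xi'(t(r)))=O(\delta)$. The solution at time $t(r)$ is at most $|x|+e(x)+mV/2$, where $e(x)=m^{-1}\log(1+e^{-2m|x|})$. The interval $[t(r),1)$ contributes at least $t(r)mV/2$ to the subtracted term. The difference of these two constants is $O(\eps\delta)$.

On $[0,t(r)]$ the equation is a time change of \eqref{eq:parisi} on $[0,r]$. We claim that adding $e$ to the terminal condition $|x|$ raises the value at $(0,0)$ by at most $\EE e(\sqrt{\xi'(r)}Z)=O(m^{-2})$. Indeed, suppose that $B$ is even and convex and that $B-A\le\bar e$, with $\bar e$ even and nonincreasing in $|x|$. After a Cole-Hopf step with parameter $m'$ and Gaussian increment $Z'$, the difference is at most
$$
\frac{\EE[\bar e\,e^{m'B}](x+Z')}{\EE[e^{m'B}](x+Z')}\le\EE\bar e(x+Z').
$$
The first bound is Jensen's inequality, and the second is Chebyshev's association inequality in the variable $|x+Z'|$. The right side is again even and nonincreasing in $|x|$, so the claim follows by induction and approximation. Altogether,
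$$
\sqrt{1+\delta}\,E_*\le\cP_r(\gamma)+\frac12\int_0^r(q-t(q))\xi''(q)\gamma(q)\dd q+O(\eps\delta)+O(\delta^2/\eps^2).
$$
By \eqref{eq:Pr}, $\cP_r(\gamma)\le E_*$. Moreover $\delta^{-1}(q-t(q))\xi''(q)\to\xi'(q)$ boundedly. Let $\delta\to0$ and then $\eps\to0$.

(b) The upper bound is given by $\tg=\gamma$. Let $\gamma_\lambda$ attain the infimum up to $\lambda^2$. Then $\br v_{\gamma_\lambda}\le\br v+\lambda$ and $\cP(\gamma_\lambda)\to E_*$. Since $v\ge d$, the functions $\gamma_\lambda$ are bounded in $L^1$. By Helly's theorem, every sequence $\lambda\to0$ has a subsequence along which they converge almost everywhere to some $\tg\in\cU$. By \eqref{eq:Pr}, $\cP_r(\tg)=\lim\cP_r(\gamma_\lambda)\le E_*$ for each $r<1$. So $\cP(\tg)\le E_*$, and $\tg=\gamma$ by uniqueness. Thus $\mathrm d\gamma_\lambda\to\mathrm d\gamma$ vaguely on $[0,1)$, and $\liminf\br v_{\gamma_\lambda}\ge\br v$. As $\cP(\gamma_\lambda)\ge E_*$, the lower bound follows.
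\end{proof}

\subsection{A comparison lemma}
Fix $0<s<\beta$ and put $\omega=1-s/\beta$. For any function $u$ on $[0,1]$, define
$$
Z_u(\sigma)=\sum_{\sigma'\in\DC}e^{\beta H^{\sigma,u}(\sigma')},\qquad G_N(u)=\log\EE\sum_{\sigma\in\DC}e^{\beta H(\sigma)}Z_u(\sigma)^{-\omega}.
$$
Sign changes of the coordinates act transitively on $\DC$ and preserve $d$ and the law of $H$. So all terms of the last sum have the same expectation. Each term is jointly log-concave in $(H,u)$, and Pr\'ekopa's theorem shows that \emph{$G_N$ is concave}.

\begin{lemma}\label{lem:compare}
For every Lipschitz margin $v$ and every $\eps>0$,
$$
\liminf_{N\to\infty}\frac1NG_N(-\eps Nv)\ge\inf_{\tg\in\cU}\bigl(s\cP(\tg)+\eps\br v_{\tg}\bigr)-\eps s\|v\|_\infty.
$$
\end{lemma}

\begin{proof}
In this proof we view functions of $d$ as functions of $|R|$. Let $u=-\eps Nv$. Differentiating $G_N$ at $u$ gives a probability measure $\mu$, charging every possible value of $|R|$, such that
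\begin{equation}\label{eq:tangent}
G_N(u')+(\beta-s)\int u'\dd\mu\le G_N(u)+(\beta-s)\int u\dd\mu\qquad\text{for all }u'.
\end{equation}
Fix $k$, put $q_j=j/k$, and split $[0,1]$ into intervals $I_0,\dots,I_k$ according to the nearest $q_j$. For large $N$, all $p_j=\mu(I_j)$ are positive. Define
$$
Z_j(\sigma)=\sum_{\sigma':\,|R(\sigma,\sigma')|\in I_j}e^{\beta H(\sigma')},\qquad A_N=\EE\sum_\sigma e^{\beta H(\sigma)}\prod_{j=0}^kZ_j(\sigma)^{-\omega p_j}.
$$
We estimate $A_N$ from both sides.

\medskip\noindent\emph{Upper bound.} Given $H$ and $\sigma$, let $u'$ equal $-\beta^{-1}\lceil\log Z_j(\sigma)\rceil$ on $I_j$. Then $Z_{u'}(\sigma)\le k+1$, and so
$$
\prod_jZ_j(\sigma)^{-\omega p_j}\le e(k+1)\,Z_{u'}(\sigma)^{-\omega}\exp\Bigl((\beta-s)\int u'\dd\mu\Bigr).
$$
When $\max|H|\le N^2$, there are only polynomially many possibilities for $u'$. The complementary event contributes at most $e^{-N^2}$ to $A_N$. Summing over $u'$ and using \eqref{eq:tangent}, we get
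\begin{equation}\label{eq:Aup}
A_N\le N^{C(k,\beta)}\exp\Bigl(G_N(u)+(\beta-s)\int u\dd\mu\Bigr)+e^{-N^2}.
\end{equation}

\noindent\emph{The cascade.} Put $\zeta_j=s/\beta+\omega(p_0+\dots+p_j)$, so that $\zeta_{-1}=s/\beta$ and $\zeta_k=1$. Let $\tg=\beta\zeta_j$ on $[q_j,q_{j+1})$. On the tree with leaves $\alpha\in\mathbb N^k$, attach to the children of each vertex of depth $j$ the points of an independent Poisson process of intensity $\zeta_jx^{-1-\zeta_j}\dd x$. Let $w_\alpha$ be the product along the path to $\alpha$, let $W=\sum_\alpha w_\alpha$, and let $\alpha\wedge\alpha'$ be the depth of the last common ancestor.

We use two standard facts \cite[Chapter 2]{PanBook}. First, $\EE W^{s/\beta}<\infty$, since $s/\beta<\zeta_0$. Second, multiplying the points of such a process by independent copies of $X>0$ has the same effect in law as multiplying them by $(\EE X^{\zeta_j})^{1/\zeta_j}$. We also need, for constants $b_j>0$, the identity
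\begin{equation}\label{eq:mecke}
\EE\sum_\alpha w_\alpha\Bigl(\sum_{\alpha'}w_{\alpha'}b_{\alpha\wedge\alpha'}\Bigr)^{-\omega}=\EE W^{s/\beta}\prod_{j=0}^kb_j^{-(\zeta_j-\zeta_{j-1})}.
\end{equation}
To see it, let $\pi_j$ be the product along the first $j$ steps of $\alpha$, with $\pi_0=1$. By the Mecke formula, the left side is a constant times
$$
\int\EE\Bigl(\sum_{j=0}^kb_j\pi_jS_j\Bigr)^{-\omega}\prod_{j=1}^k\pi_j^{\zeta_j-\zeta_{j-1}-1}\dd\pi_j.
$$
Here $S_k=1$, and for $j<k$ the variable $S_j$ is the total weight of the subtrees branching off at depth $j$, divided by $\pi_j$. Its law does not depend on $\pi$. The substitution $\pi_j\mapsto\pi_jb_0/b_j$ reduces \eqref{eq:mecke} to the trivial case $b\equiv1$.

\medskip\noindent\emph{Lower bound.} Let $\theta(q)=q\xi'(q)-\xi(q)$. Take independent Gaussian fields $Y,z_1,\dots,z_N$ on the leaves, where $Y$ has covariance $N\theta(q_{\alpha\wedge\alpha'})$ and each $z_i$ has covariance $\xi'(q_{\alpha\wedge\alpha'})$. For $\sigma\in\{-1,1\}^N$ set
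$$
H_t(\sigma,\alpha)=\sqrt t\,\bigl(H(\sigma)+Y(\alpha)\bigr)+\sqrt{1-t}\,\sum_iz_i(\alpha)\sigma_i.
$$
The derivative in $t$ of its covariance is $N\Delta$, where, with $Q=q_{\alpha\wedge\alpha'}$,
$$
\Delta=\xi(R)-\xi(Q)-\xi'(Q)(R-Q)\ge0.
$$
Note that $\Delta$ vanishes on the diagonal. Call $(\sigma',\alpha')$ a \emph{competitor} of $(\sigma,\alpha)$ if $R(\sigma,\sigma')\in I_{\alpha\wedge\alpha'}$. This includes $(\sigma,\alpha)$ itself. Define
$$
F_t(\sigma,\alpha)=w_\alpha e^{\beta H_t(\sigma,\alpha)}\Bigl(\sum_{\text{competitors}}w_{\alpha'}e^{\beta H_t(\sigma',\alpha')}\Bigr)^{-\omega},\qquad\Lambda(t)=\EE\sum_{\sigma,\alpha}F_t(\sigma,\alpha).
$$
Condition on the weights $w$ and fix $(\sigma,\alpha)$. Give it the label $0$, and give the labels $1,2$ to independent samples from the Gibbs measure on its competitors. Gaussian integration by parts yields
$$
\frac{\mathrm d}{\mathrm dt}\EE F_t=\frac{\beta^2N}2\,\EE\bigl[F_t\bigl(\omega(\omega+1)\Delta_{12}-2\omega\Delta_{01}\bigr)\bigr]\ge-\frac{C\beta^2N}{k^2}\,\EE F_t,
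$$
because $\Delta_{12}\ge0$ and $\Delta_{01}\le C/k^2$. To justify this, integrate the inequality for a finite set of competitors containing $(\sigma,\alpha)$, and then use dominated convergence. Summing over $(\sigma,\alpha)$ gives $\Lambda(1)\ge e^{-C\beta^2N/k^2}\Lambda(0)$.

At $t=0$, enlarge the set of competitors to all pairs. The second standard fact, applied from the leaves to the root, gives
$$
\Lambda(0)\ge\EE\Bigl(\sum_\alpha w_\alpha e^{\beta\sum_i|z_i(\alpha)|}\Bigr)^{s/\beta}=e^{sN\Phi(0,0)}\,\EE W^{s/\beta},
$$
where $\Phi$ solves \eqref{eq:parisi} for $\tg$. At $t=1$, the same fact replaces $e^{\beta Y(\alpha)}$ by the constant $\exp(\frac{\beta N}2\int q\xi''\tg)$. Condition on $H$ and apply \eqref{eq:mecke} with $b_j=\sum_{\sigma':R(\sigma,\sigma')\in I_j}e^{\beta H(\sigma')}\ge Z_j(\sigma)$. This gives
$$
\Lambda(1)\le2\exp\Bigl(\frac{sN}2\int_0^1q\xi''\tg\Bigr)\,\EE W^{s/\beta}\,A_N.
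$$
Hence $2A_N\ge\exp(sN\cP(\tg)-C\beta^2N/k^2)$. Finally,
$$
(\beta-s)\int v\dd\mu\ge\br v_{\tg}-s\|v\|_\infty-C\beta/k.
$$
Combine these two bounds with \eqref{eq:Aup}, and let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}
Let $F_N(u)=\log\cN_H(u)$ for functions with $u(0)=0$. It is nonincreasing in $u$. By symmetry and Pr\'ekopa's theorem it is also concave, since the set of pairs $(H,u)$ for which a given $\sigma$ is a $u$-peak is convex. Weighting by $e^{sH(\sigma)}$ shifts the mean of $H$ by $sN\rho(\sigma,\cdot)$, so for real $s$,
\begin{equation}\label{eq:CM}
\EE\sum_\sigma e^{sH(\sigma)}\one\{\sigma\text{ is a $u$-peak}\}=e^{s^2N/2}\,\cN_H(u-sNd).
\end{equation}
Taking $u=0$ and $s=-\lambda$, and using Jensen's inequality, we get
\begin{equation}\label{eq:dirD}
\liminf_N\frac1NF_N(\lambda Nd)\ge-\lambda E_*-\lambda^2/2.
\end{equation}

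\begin{lemma}\label{lem:macro}
For every margin $u$,
$$
\liminf_{\eps\downarrow0}\liminf_{N\to\infty}\frac{F_N(\eps Nu)}{\eps N}\ge-\br u.
$$
\end{lemma}

\begin{proof}
Fix $\eta>0$ and choose $c>0$ with $cd-u\ge d$. Choose a Lipschitz margin $v$ with $d\le v\le cd-u$ and $\br v\ge\br{cd-u}-\eta$, such that $v=d$ on some interval $[0,2r]$. Put $s=\eps^{2/3}$ and $u_N=-\eps Nv$. By Lemmas \ref{lem:compare} and \ref{lem:parisi}(b),
\begin{equation}\label{eq:Glow}
\liminf_N\frac1NG_N(u_N)\ge sE_*+\eps\br v-o(\eps),
\end{equation}
where the error does not depend on $\beta$.

We next pass from $G_N$ to $F_N$, using the argument of Ekeland's variational principle \cite{Eke}. Let $D(\sigma)=\max H^{\sigma,u_N}-H(\sigma)\ge0$. Then
$$
e^{\beta H(\sigma)}Z_{u_N}(\sigma)^{-\omega}\le e^{sH(\sigma)-(\beta-s)D(\sigma)}.
$$
Fix a small $\delta$. The terms with $D(\sigma)>\delta N$ have total expectation at most $2^Ne^{s^2N/2-(\beta-s)\delta N}$. By \eqref{eq:Glow}, this is negligible once $\beta$ is large.

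If $D(\sigma)\le\delta N$, let $\tilde\sigma$ maximize $H^{\sigma,u_N-\eps^2Nd}$. Then $H(\tilde\sigma)\ge H(\sigma)$ and $d(\sigma,\tilde\sigma)\le\delta/\eps^2$. For every $\sigma'$,
$$
H(\sigma')-H(\tilde\sigma)\le\eps N\bigl(v(d(\sigma,\sigma'))-v(d(\sigma,\tilde\sigma))\bigr)+\eps^2Nd(\tilde\sigma,\sigma').
$$
For small $\delta$, the difference in parentheses is at most $v(d(\tilde\sigma,\sigma'))+\eps\,d(\tilde\sigma,\sigma')$. This follows from the triangle inequality when $d(\tilde\sigma,\sigma')\le r$, and from the Lipschitz bound on $v$ otherwise. So $\tilde\sigma$ is a $(u_N-2\eps^2Nd)$-peak. Each $\tilde\sigma$ arises from at most $e^{o_\delta(1)N}$ points $\sigma$. Apply \eqref{eq:CM} and \eqref{eq:Glow}, let $\delta\to0$, and note that $s^2=o(\eps)$. We obtain
$$
\liminf_N\frac1NF_N\bigl(-\eps Nv-(s+2\eps^2)Nd\bigr)\ge sE_*+\eps\br v-o(\eps).
$$
Average this with \eqref{eq:dirD} for $\lambda=s+2\eps^2+c\eps$. Concavity and monotonicity give
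$$
\liminf_N\frac1NF_N\Bigl(\frac\eps2Nu\Bigr)\ge\liminf_N\frac1NF_N\Bigl(\frac\eps2N(cd-v)\Bigr)\ge\frac\eps2\bigl(\br v-cE_*\bigr)-o(\eps).
$$
By Lemma \ref{lem:parisi}(a), $\br v-cE_*\ge-\br u-\eta$.
\end{proof}

We prove Theorem \ref{thm:gap} in a form which allows for perturbations. Call $L$ \emph{admissible} if
$$
L=H+Y+\max_i(a_i+y_i).
$$
Here $a$ and $\Sigma$ are fixed and $y$ is as in Section \ref{sec:reduction}. The field $Y$ is independent, centered and Gaussian, with covariance $\kappa_N(\rho)$ satisfying $\kappa_N(1)-\kappa_N(\rho)\le d\log^2N$ for large $N$. In particular, $H$ is admissible.

\begin{proposition}\label{prop:peaks}
If $L$ is admissible and $u$ is a margin, then $\cN_L(u)\to e^{-\br u}$.
\end{proposition}

For $u\ge0$ only the ground state can be a $u$-peak, so this contains Theorem \ref{thm:gap}.

\begin{proof}
Let $\cN_i(u)$ count only the peaks $\sigma$ at which $i$ is the least index maximizing $a_i+y_i(\sigma)$. For fixed $\sigma$, the probability $\pi_i$ of the latter event does not depend on $N$, and we discard the indices with $\pi_i=0$. As before, $F_i=\log\cN_i$ is concave. Also $\sum_i\cN_i(0)=1$.

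Fix $\sigma$. With probability tending to one, all the fields $Y+y_j$ satisfy
$$
|(Y+y_j)(\sigma')-(Y+y_j)(\sigma)|\le N^{3/4}d(\sigma,\sigma')\qquad\text{for all }\sigma'.
$$
Indeed, at Hamming distance $h\le N/2$ there are at most $N^h$ points, and each fails with probability at most $2\exp(-ch\sqrt N/\log^2N)$. Since these fields are independent of $H$,
$$
\cN_i(\eps Nu)\ge(\pi_i-o(1))\,\cN_H(\eps Nu+N^{3/4}d).
$$
By concavity and $F_i(0)\le0$,
$$
F_i(u)-F_i(0)\ge\frac{F_i(\eps Nu)-F_i(0)}{\eps N}\ge\frac{F_i(\eps Nu)}{\eps N}.
$$
Apply Lemma \ref{lem:macro} to $u+\eta d$ and let $\eta\to0$. This gives $\liminf(F_i(u)-F_i(0))\ge-\br u$. The same holds for $-u$, while $F_i(u)+F_i(-u)\le2F_i(0)$. Therefore $F_i(u)-F_i(0)\to-\br u$, and it remains to sum over $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jumps}]
For $\sigma\ne\sigma'$, let $p(\sigma,\sigma')$ be the density of $H(\sigma)-H(\sigma')$ at $0$, multiplied by the conditional probability that both points are then maximizers. Put $\nu_N=\sum p(\sigma,\sigma')\delta_{d(\sigma,\sigma')}$. For fixed $\sigma$, distinct $\sigma'$ define distinct hyperplanes in the space of disorder, because three points of a sphere are never collinear. Hence the derivative of $F_N(\lambda u)$ at $\lambda=0$ is $-\int u\dd\nu_N$. These concave functions of $\lambda$ converge to $-\lambda\br u$, so $\int u\dd\nu_N\to\br u$ for every margin $u$.

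The rotated disorder is stationary in $\theta$, and at each $\theta$ it is independent of its derivative. By Rice's formula \cite{AW}, jumps $\sigma\to\sigma'$ occur at rate
$$
p(\sigma,\sigma')\,\EE\bigl(H(\sigma';\bg')-H(\sigma;\bg')\bigr)_+=p(\sigma,\sigma')\sqrt{Nd(\sigma,\sigma')/\pi}.
$$
Now take $u=h\sqrt d$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
It remains to prove Proposition \ref{prop:cavity} and the ultrametricity in (iii).

\subsection{Invariance of the landscape}
\begin{lemma}\label{lem:stable}
Let $L$ be admissible. Let $Z$ be an independent centered Gaussian field with covariance $\kappa(\rho)$, where $\kappa$ is a fixed power series with nonnegative coefficients and $\kappa'(1)<\infty$. Let $\sigma_t$ maximize $L+tZ$. Then $Z(\sigma_t)$ has exponential moments bounded in $N$, and
$$
\EE\max(L+Z)-\EE\max L\longrightarrow\tfrac12\br{\kappa(1)-\kappa(1-d)}.
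$$
\end{lemma}

\begin{proof}
Put $u=\kappa(1)-\kappa(1-d)$. As in \eqref{eq:CM}, and by Proposition \ref{prop:peaks},
$$
\EE e^{\lambda Z(\sigma_t)}=e^{\lambda^2\kappa(1)/2}\,\cN_{L+tZ}(-\lambda tu)\longrightarrow e^{\lambda^2\kappa(1)/2+\lambda t\br u}.
$$
So $\frac{\mathrm d}{\mathrm dt}\EE\max(L+tZ)=\EE Z(\sigma_t)\to t\br u$. This derivative is monotone in $t$, so we may integrate over $[0,1]$.
\end{proof}

Let $Y_p$, $p\ge1$, be independent Gaussian fields with covariance $\rho^p$. From now on,
$$
L=H+t_N\sum_{p\ge1}2^{-p/2}Y_p,\qquad t_N\to\infty,\quad t_N^2\le\log N.
$$
We will prove Proposition \ref{prop:cavity} with $L$ in place of $H$, for every such sequence $t_N$. This is enough. Indeed, for constant $t_N$, Lemma \ref{lem:stable} shows that the perturbation shifts the two expectations in the proposition by the same amount, up to $o(1)$. The same is then true if $t_N\to\infty$ slowly enough.

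Let $\sigma^*$ now denote the maximizer of $L$.

\begin{lemma}\label{lem:inv}
Let $u$ be a polynomial margin. Uniformly over measurable $|G|\le1$ which are unchanged when a constant is added to the landscape,
$$
\EE\sum_\sigma\one\{\sigma\text{ is a $u$-peak}\}\,G(L^{\sigma,u})=e^{-\br u}\,\EE G(L)+o(1).
$$
\end{lemma}

\begin{proof}
Write $u=\sum_pb_p(\rho^p-1)$ and $e_p=2^{p/2}b_p/t_N$. Up to a constant, $L^{\sigma,u}$ is obtained from $L$ by shifting each $Y_p$ by $e_p\rho(\sigma,\cdot)^p$. So the left side equals $\EE[G(L)\Theta]$, where
$$
\Theta=\exp\sum_p\bigl(e_pY_p(\sigma^*)-e_p^2/2\bigr).
$$
Taking $G=1$ gives $\EE\Theta=\cN_L(u)$ and $\EE\Theta^2=e^{\sum e_p^2}\cN_L(2u)$. Since $\sum e_p^2\to0$, Proposition \ref{prop:peaks} shows that $\Theta\to e^{-\br u}$ in $L^2$.
\end{proof}

\subsection{The low-lying states form a tree}
Let $\cS_T=\cS_T(L)=\{\sigma:L(\sigma)\ge\max L-T\}$. For $x\in\cS_T$ and $K>0$, let $\sigma$ maximize $L-Kd(x,\cdot)$. By the triangle inequality,
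\begin{equation}\label{eq:ekeland}
\sigma\in\cS_T,\qquad d(x,\sigma)\le T/K,\qquad\sigma\text{ is a $(-Kd)$-peak},\qquad\cS_T\subset\cS_{T+K}(L^{\sigma,-Kd}).
\end{equation}
Since $\cN_L(-Kd)$ is bounded in $N$, the number of balls of a given radius needed to cover $\cS_T$ is tight.

Say that a symmetric $n\times n$ matrix $D$ with zero diagonal is \emph{$\eta$-realized} if, for some $T$,
$$
\limsup_N\PP\bigl(\exists\,\sigma^1,\dots,\sigma^n\in\cS_T:\ |d(\sigma^a,\sigma^b)-D_{ab}|\le\eta\text{ for all }a,b\bigr)>0.
$$

\begin{lemma}\label{lem:dup}
Suppose that $n\ge2$, that $D$ is $\eta$-realized, and that its off-diagonal entries lie in $[c,1]$, where $c\ge6\eta$. For every $\ell$ there is a $5\eta$-realized matrix in which the first point is replaced by $\ell$ copies. Each copy is at distance $D_{1a}$ from point $a\ge2$, the distances between copies lie in $[c,1]$, and the other entries are unchanged.
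\end{lemma}

\begin{proof}
Apply \eqref{eq:ekeland} to $x=\sigma^1$ with $K=T/\eta$, and then Lemma \ref{lem:inv} with $u=-Kd$. Put $T'=T+K$. Along a subsequence, the following event has probability at least some $p>0$. There are \emph{companions} $\sigma^2,\dots,\sigma^n\in\cS_{T'}$ such that $(\sigma^*,\sigma^2,\dots,\sigma^n)$ has distance matrix within $2\eta$ of $D$.

We have $m:=\Gamma([c-3\eta,1])>0$. Otherwise, apply Proposition \ref{prop:peaks} to a nonnegative margin which vanishes on $[0,c-3\eta]$ and exceeds $T'$ on $[c-2\eta,1]$. It would show that companions exist with vanishing probability.

Choose $V$ such that $\cS_{2T'+2}$ is covered by $V$ balls of radius $\eta$, except with probability $p/4$. Choose $t$ with $\frac p2e^{tm-\br d}>\ell V^{n-1}+1$. Then choose $V'$ such that $\cS_{2t}$ is covered by $V'$ such balls, except with probability $p/4$. Let $\cE$ be the set of landscapes which have companions and both covers. Thus $\PP(L\in\cE)\ge p/2$.

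Let $u_0$ be $0$ on $[0,c-4\eta]$, equal to $-t$ on $[c-3\eta,1]$, and linear in between. Choose a polynomial margin $u$ with $0<u-u_0\le d$ on $(0,1]$. Let $\cM$ be the set of $u$-peaks $\sigma$ with $L^{\sigma,u}\in\cE$. Since $\br u\le\br d-tm$, Lemma \ref{lem:inv} gives $\EE|\cM|\ge\ell V^{n-1}+1$ for large $N$ in the subsequence.

Two distinct $u$-peaks satisfy $u(d(\sigma,\sigma'))\le0$, so they are more than $c-4\eta\ge2\eta$ apart. If $\sigma\in\cM$, then $\max L\le L(\sigma)+t$, and its companions satisfy $L(\sigma^a)\ge L(\sigma)+t-T'-1$. Therefore $\sigma\in\cS_t$, its companions lie in $\cS_{T'+1}$, and
$$
\cS_t\subset\cS_{2t}(L^{\sigma,u}),\qquad\cS_{T'+1}\subset\cS_{2T'+2}(L^{\sigma,u}).
$$
The first inclusion shows that $|\cM|\le V'$ always. So $|\cM|>\ell V^{n-1}$ with probability at least $1/V'$.

On this event, the second inclusion and the pigeonhole principle give $\ell$ points of $\cM$ whose companions lie in the same sequence of balls. Keep these points and the companions of the first one. Their distances to the companions are within $4\eta$ of the prescribed ones. Rounding their mutual distances to a finite $\eta$-net of $[c,1]$ finishes the proof.
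\end{proof}

\begin{lemma}\label{lem:ultra}
Fix $T$. For each $\eta>0$, with probability tending to one, all triples in $\cS_T$ satisfy
\begin{equation}\label{eq:ultra}
d(\sigma^1,\sigma^2)\le\max\bigl(d(\sigma^1,\sigma^3),d(\sigma^2,\sigma^3)\bigr)+\eta.
\end{equation}
If $r\in(0,1)$ is not an atom of $\Gamma$, then with probability tending to one the relation $d<r$ is transitive on $\cS_T$.
\end{lemma}

\begin{proof}
If the first claim fails, then by compactness some triangle with sides $a>b\ge c>0$ is $\eta$-realized for all $\eta>0$. Apply Lemma \ref{lem:dup} to both endpoints of the side $c$. For any $\eps>0$ and $\ell$, we get a point $x$ and two sets $A,B$ of $\ell$ points each, with the following distances up to an error $\eps$. The point $x$ is at distance $a$ from $A$ and $b$ from $B$. Distances between $A$ and $B$ equal $c$, and distances within each set are at least $c$.

Since $\rho=1-d$ is a covariance, we can view these points as unit vectors with inner product $\rho$. The barycenters satisfy $|\bar A|^2,|\bar B|^2\le1-c+\eps+1/\ell$ and $\bar A\cdot\bar B\ge1-c-\eps$. Hence
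$$
a-b-2\eps\le x\cdot(\bar B-\bar A)\le\sqrt{4\eps+2/\ell},
$$
which is false for small $\eps$ and large $\ell$.

For the second claim, take $\eta<r/4$ and suppose that \eqref{eq:ultra} holds but transitivity fails. Then some $x,x'\in\cS_T$ have $r\le d(x,x')\le r+\eta$. Let $\sigma$ be given by \eqref{eq:ekeland} with $K=2T/r$. By \eqref{eq:ultra}, $|d(\sigma,x')-r|\le2\eta$. So the maximizer of $L^{\sigma,-Kd}$ has a competitor at such a distance, within energy $T+K$. By Lemma \ref{lem:inv} and Proposition \ref{prop:peaks}, the probability of this is at most
$$
e^{K\br d}\,(T+K+1)\,\Gamma([r-3\eta,r+3\eta])+o(1).
$$
Let $\eta\to0$.
\end{proof}

\subsection{Integrating out the noise}
Fix $\eps\in(0,1)$ and points $1>r_1>\dots>r_k>r_{k+1}=0$. We choose them so that none of $r_1,\dots,r_k$ is an atom of $\Gamma$ and all the gaps, including $1-r_1$, are at most $\eps$. Put $m_j=\Gamma([r_j,1])$.

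Call a set \emph{nice} if the relations $d<r_j$, $j\le k$, are transitive on it. Such a set splits into nested classes of levels $1,\dots,k$. Attach to it independent Gaussian \emph{marks}: a root mark $\mathsf g_0\sim N(0,(1-r_1)\Sigma)$, and a copy of $\mathsf g_j\sim N(0,(r_j-r_{j+1})\Sigma)$ for each class of level $j$. Let $y^j(\sigma)\in\RR^n$ be the sum of the root mark and the marks of the classes of $\sigma$ up to level $j$. Then $y^k$ has covariance $(1-\tilde d)\Sigma$, where
\begin{equation}\label{eq:round}
|d-\tilde d|\le\min(d,\eps).
\end{equation}
Put $w=\max_i(a_i+y_i)$ and $\tilde w=\max_i(a_i+y_i^k)$. For a field $V$, define
$$
E_T(V)=\EE\Bigl[\one\{\cS_T\text{ is nice}\}\Bigl(\max_{\cS_T}(L+V)-\max L\Bigr)\Bigr].
$$
Let $\tilde\Psi$ solve \eqref{eq:Psi} with $\gamma$ replaced by the step function which equals $m_j$ when $1-\xi(q)\in(r_{j+1},r_j]$, and $0$ when $1-\xi(q)>r_1$. This step function tends to $\gamma$ in $L^1$ as $\eps\to0$.

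\begin{lemma}\label{lem:tree}
$\displaystyle\lim_{T\to\infty}\limsup_{N\to\infty}|E_T(\tilde w)-\tilde\Psi(0,a)|=0$.
\end{lemma}

\begin{proof}
Put $A=T/2$. Let $B_k(x)$ be $\max_i(a_i+x_i)$ truncated to $[-A,A]$, and define
$$
B_{j-1}(x)=\frac1{m_j}\log\EE e^{m_jB_j(x+\mathsf g_j)}.
$$
Then $|B_j|\le A$, and $\EE B_0(\mathsf g_0)\to\tilde\Psi(0,a)$ as $A\to\infty$. The highest point of a level-$k$ class of $\cS_T$ is a $(-Td/r_k)$-peak, so the expected number of these classes is at most $e^{T\br d/r_k}+o(1)$. By the Gaussian tail of $\tilde w$,
$$
\limsup_N\bigl|E_T(\tilde w)-E_T(B_k(y^k))\bigr|\le Ce^{T\br d/r_k-cT^2},
$$
which tends to $0$ as $T\to\infty$. By Lemma \ref{lem:ultra}, $E_T(B_0(y^0))\to\EE B_0(\mathsf g_0)$. So it suffices to show, for fixed $T$ and $j$, that
\begin{equation}\label{eq:step}
E_T(B_j(y^j))-E_T(B_{j-1}(y^{j-1}))\longrightarrow0.
\end{equation}

Let each level-$j$ class independently use $X=B_j(y^j)$ with probability $t$, and $X=B_{j-1}(y^{j-1})$ otherwise. We include these choices among the marks. Define
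$$
h_x(y)=\PP\bigl(B_j(y+\mathsf g_j)>x\bigr)-\one\{B_{j-1}(y)>x\}.
$$
The definition of $B_{j-1}$ says that
\begin{equation}\label{eq:orth}
\int_{-A}^Ah_x(y)e^{m_jx}\dd x=0\qquad\text{for all }y.
\end{equation}
Switch the classes one at a time, and write the change in a maximum as an integral over levels $x$. This gives
$$
\frac{\mathrm d}{\mathrm dt}E_T(X)=\int_{-A}^AI_N(x,h_x)\dd x,
$$
where $I_N(x,h)$ is the expectation, on the event that $\cS_T$ is nice, of the sum of $h(y^{j-1}(\sigma))$ over the highest points $\sigma$ of level-$j$ classes which satisfy
\begin{equation}\label{eq:beat}
L(\sigma)+x>L(\sigma')+X(\sigma')\qquad\text{for all }\sigma'\in\cS_T\text{ with }d(\sigma,\sigma')\ge r_j.
\end{equation}
We claim that $I_N(x,h)$ depends on $x$ only through a factor $e^{m_jx}$, up to $o(1)$.

It is enough to treat $0\le h\le1$. For a landscape $L'$ with maximizer $\sigma$, define
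$$
G_h(L')=\EE_{\text{marks}}\Bigl[h(y^{j-1}(\sigma))\,\one\bigl\{L'(\sigma')+X(\sigma')+A<L'(\sigma)\text{ whenever }d(\sigma,\sigma')\ge r_j\bigr\}\Bigr].
$$
Only points of $\cS_T(L')$ can violate the condition. We therefore use marks on this set, and put $G_h=0$ if it is not nice. Let
$$
J(u)=\sum_\sigma\one\{\sigma\text{ is a $u$-peak}\}\,G_h(L^{\sigma,u}),\qquad u_x=-(x+A)\one_{[r_j,1]}.
$$
Choose polynomial margins $u^-\le u_x\le u^+$ with $\br{u^+-u^-}$ arbitrarily small. This is possible because $r_j$ is not an atom. Let $T'$ be large in terms of $A$ and $\|u^\pm\|_\infty$.

Suppose that $\cS_{T'}$ is nice. Then all the marks involved can be defined on $\cS_{T'}$. A point $\sigma$ counted in $I_N$ satisfies $L(\sigma)+x\ge\max L-A$, so the inequality in \eqref{eq:beat} is automatic for $\sigma'\notin\cS_T$. Thus the sum defining $I_N$, averaged over the marks, is exactly $J(u_x)$. Lowering competitors can only help, so $J(u^+)\le J(u_x)\le J(u^-)$.

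The event that $\cS_{T'}$ is not nice contributes $o(1)$ to all these expectations. Indeed, each sum is bounded by the number of $u^-$-peaks. For such a peak $\sigma$, the set $\cS_{T'+2\|u^-\|_\infty}(L^{\sigma,u^-})$ contains $\cS_{T'}$, so it is not nice either, and Lemmas \ref{lem:inv} and \ref{lem:ultra} apply.

Now apply Lemma \ref{lem:inv} to $u^\pm$, and use $\br{u_x}=-(x+A)m_j$. We obtain
$$
I_N(x,h)=e^{m_j(x+A)}\,\EE G_h(L)+o(1).
$$
The map $h\mapsto\EE G_h(L)$ is integration against a measure of mass at most one, which does not depend on $x$. By \eqref{eq:orth} and bounded convergence in $x$ and $t$, this proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cavity}]
We first remove the restriction to $\cS_T$. Put $M_\lambda=\max(L+\lambda w)-\max L$. Outside $\cS_T$ we have $L+w-\max L\le(M_2-T)/2$. So restricting the maximum to $\cS_T$ lowers $M_1$ by at most $((M_2-T)/2-w(\sigma^*))_+$. Also $M_\lambda$ is at least $\lambda w(\sigma^*)$, and at most $\lambda\max_i(a_i+y_i(\sigma^i))$, where $\sigma^i$ maximizes $L+\lambda y_i$. By Lemma \ref{lem:stable}, $M_1$ and $M_2$ are bounded in $L^2$. Together with Lemma \ref{lem:ultra}, this gives
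\begin{equation}\label{eq:trunc}
\lim_{T\to\infty}\limsup_N|\EE M_1-E_T(w)|=0.
\end{equation}

We next compare $w$ with $\tilde w$. Let $Z$ be an independent Gaussian field with covariance $2\eps\max_{i,j}|\Sigma_{ij}|\,\rho^{\lceil1/\eps\rceil}$. Its squared increments lie between $2\max|\Sigma_{ij}|\min(d,\eps)$ and $C\min(d,\eps)$. Condition on $L$, and apply the Sudakov-Fernique inequality, in its version for equal means \cite{Vit}, on the index set $\cS_T\times\{1,\dots,n\}$. By \eqref{eq:round}, for $0<\lambda\le1$,
$$
E_T(w)\le E_T(\tilde w+Z),\qquad E_T(\lambda\tilde w)\le E_T(\lambda w+Z).
$$
For $\theta\in(0,1)$ and $V$ independent of $Z$, convexity of the maximum and Lemma \ref{lem:stable} give
$$
E_T(V+Z)\le(1-\theta)E_T\Bigl(\frac V{1-\theta}\Bigr)+\frac C\theta\br{\min(d,\eps)}+o(1).
$$
Taking $\lambda=1-\theta$, we obtain the two bounds
$$
\frac{E_T(\lambda\tilde w)-\mathrm{err}}\lambda\le E_T(w)\le\lambda E_T(\tilde w/\lambda)+\mathrm{err},\qquad\mathrm{err}=\frac C\theta\br{\min(d,\eps)}+o(1).
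$$
Lemma \ref{lem:tree} applies to the multiples of $\tilde w$. Multiplying $\tilde w$ by $\lambda$ multiplies both the order parameter and the value $\tilde\Psi(0,a)$ by $\lambda$, so the limit is continuous in $\lambda$. Since $\br d<\infty$, we have $\br{\min(d,\eps)}\to0$ as $\eps\to0$. Let $N\to\infty$, $T\to\infty$, $\eps\to0$ and $\theta\to0$, in this order. By \eqref{eq:trunc}, $\EE M_1\to\Psi(0,a)$.
\end{proof}

It remains to check ultrametricity. We have proved Proposition \ref{prop:cavity} for both $H$ and $L$, with the same limit. By Lemma \ref{lem:stable}, the estimate \eqref{eq:probe} also holds for $L$ in the limit $N\to\infty$. The argument of Section \ref{sec:reduction} thus shows that the maximizers $\sigma^i$ of $L+y_i$ have the same limiting overlap array as those of $H+y_i$. Their depths satisfy $\max L-L(\sigma^i)\le y_i(\sigma^i)-y_i(\sigma^*)$, so they are tight by Lemma \ref{lem:stable}. By \eqref{eq:ultra}, the limiting array is ultrametric. Theorem \ref{thm:main} follows. \qed

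\end{document}
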